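\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\im}{\mathrm{Im}\,}

\begin{document}

\title{Genus $g$ Partition Functions and the Slope of the Moduli Space of Curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the sewing expansion of genus $g$ Teichm\"uller modular forms, a class which contains the partition functions of holomorphic vertex operator algebras. The number of terms needed to determine such a form is governed by the slope $s_g$ of the moduli space of curves. We prove that
\[
\frac{12\pi^2-o(1)}{\log^2 g}\leq s_g\leq \frac{48\pi^2+o(1)}{\log^2 g}.
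\]
In particular $s_g\to 0$, which disproves the weak slope conjecture $s_g\geq 6$. The lower bound replaces earlier bounds of order $1/g$. Consequences for partition functions and for the Schottky problem are described.
\end{abstract}

\section{Introduction}

This paper concerns the extent to which modular invariance determines a partition function of higher genus. Mason, Tuite and Zuevsky \cite{MTZ}, building on the work of Zhu \cite{Z}, computed torus $n$-point functions and their modular properties in order to form higher genus partition functions from them by sewing \cite{T}, \cite{MT}. For a holomorphic Vertex Operator Algebra (VOA) of central charge $c$, the genus $g$ partition function is now known to be a Teichm\"uller modular form of weight $c/2$ \cite{Co}, \cite{CC}. Sewing on a handle expresses it as a power series whose $n$th term comes from the states of weight $n$. The basic question is how many terms are needed to fix all the others. At genus one, a nonzero modular form of weight $k$ vanishes at the cusp to order at most $k/12$, so the states of weight at most $c/24$ suffice. At genus $g$ the number $12$ is replaced by the \emph{slope} of the moduli space $\Mb_g$ of stable curves. Here we find the order of magnitude of the slope.

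The slope $s_g$ is the infimum of $k/n$ over nonzero forms of weight $k$ which vanish to order at least $n$ along the boundary of $\Mb_g$. Harris and Morrison \cite{HM} conjectured that $s_g\geq 6+12/(g+1)$, the value given by the Brill--Noether divisors. Counterexamples were found by Farkas and Popa \cite{FP} and by Farkas \cite{Fa}, but all of them have slope greater than $6$. The weak slope conjecture asserts that $s_g\geq 6$ for every $g$. On the other side, the lower bounds of Harris and Morrison, Chen \cite{Ch} and Pandharipande \cite{P} are of order $1/g$ at best. The survey \cite{CFM} discusses the resulting problem of deciding whether $s_g$ tends to $0$, to $6$, or to something in between. To our knowledge neither side has since been improved asymptotically. The problem bears directly on VOA theory, since slope bounds are the geometric input to the uniqueness results for the partition functions of the Moonshine module in \cite{Co}, \cite{CC}.

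Our main result (Theorem \ref{Theorem_main}) is that
\begin{equation}
\frac{12\pi^2-o(1)}{\log^2 g}\leq s_g\leq \frac{48\pi^2+o(1)}{\log^2 g}
\qquad (g\to\infty).  \label{main}
\end{equation}
The same bounds hold for the slope $\sigma_g$ defined using nonseparating degenerations alone. Thus the weak slope conjecture is false, and so is every positive lower bound independent of $g$. For partition functions, (\ref{main}) shows that about $c\log^2 g/(24\pi^2)$ terms of the sewing expansion always suffice. For general Teichm\"uller modular forms this number cannot be reduced by more than a factor of $4$.

The upper bound is a dimension count. Comparing the number of modular forms with the number of boundary conditions is the method used by Tai \cite{Ta} for abelian varieties. On $\Mb_g$ a single comparison gives only a constant bound. We instead count conditions simultaneously on a whole chain of spaces $\Mb_{G,2},\Mb_{G-1,4},\ldots$, each of which is sewn into the preceding one. A weighted sum of the dimensions then decays at most exponentially with the order of vanishing, and so never reaches zero. Mirzakhani's estimates for Weil--Petersson volumes \cite{M2} show that part of what survives lies near the top of the chain. The argument was suggested by the Lov\'asz local lemma, and by the theorem of Mirzakhani and Petri \cite{MP} that a random surface of large genus has, with positive probability, no geodesic below a given length.

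The lower bound comes from a maximum principle, in the tradition of the vanishing theorems of Siegel, Eichler and Poor--Yuen \cite{PY} for Siegel modular forms. We deform a surface along its widest annulus and bound the curvature of the Hodge bundle by that of the annulus alone. The bound is evaluated by means of the quasimodular Eisenstein series $E_2$. The use of a short geodesic with a wide collar follows Buser and Sarnak \cite{BS}.

The sections are arranged in the following way. Section 2 reviews line bundles on moduli spaces, slopes and Weil--Petersson volumes. In Section 3 we derive the sewing recursion and use it to produce forms of small slope. Section 4 contains the lower bound. In Section 5 we compare separating with nonseparating degenerations and complete the proof of (\ref{main}). Section 6 gives the consequences for partition functions and Siegel modular forms. Two standard facts about positivity are proved in the Appendix.

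Throughout, we work over $\mathbb{C}$, and $\mathbb{H}$ denotes the upper half plane. Tensor products of line bundles are written additively. A real divisor class is \emph{pseudo-effective} if it is a limit of effective classes. Logarithms are natural.

\section{Some Moduli Space Theory}

\subsection{Tautological Line Bundles}

We refer to \cite{ACG} for the material of this subsection. Let $\Mb_{g,m}$ be the stack of stable curves of genus $g$ with $m$ marked points. It is smooth and irreducible of dimension $3g-3+m$. Let $\lambda$ be the determinant of the Hodge bundle and let $\psi_1,\ldots,\psi_m$ be the cotangent lines at the marked points. Let $\delta$ be the line bundle of the whole boundary. Let $\delta_0$ be that of the reduced irreducible divisor $\Delta_0$ of curves with a nonseparating node, with $\delta_0=0$ in genus zero. On $\Mb_g$ we have $\delta=\sum_{0\leq i\leq g/2}\delta_i$, where for $i\geq 1$ the divisor $\Delta_i$ consists of curves with a node cutting off genus $i$. We put
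\begin{equation}
\kappa=12\lambda-\delta+\sum_{i=1}^m\psi_i.  \label{kappa}
\end{equation}
Then $\kappa$ is ample, each $\psi_i$ is nef and big, and $\lambda$ is big on $\Mb_g$.

The sewing map $\xi:\Mb_{g-1,m+2}\to\Mb_{g,m}$, which identifies the last two points, has image $\Delta_0$. It satisfies
\begin{equation}
\xi^*\kappa=\kappa,\qquad \xi^*\psi_i=\psi_i,\qquad
\xi^*\delta_0=\delta_0-\psi_{m+1}-\psi_{m+2}+\Sigma,  \label{xi}
\end{equation}
where $\Sigma$ is the effective divisor of curves with a node separating the last two points.

For the map $\pi:\Mb_{g,m}\to\Mb_{g,m-1}$ which forgets the last point we have
\begin{equation}
\kappa=\pi^*\kappa+\psi_m,\qquad \delta_0=\pi^*\delta_0,\qquad
\psi_m\cdot\psi_i=\psi_m\cdot\pi^*\psi_i\quad (i<m),  \label{pi1}
\end{equation}
as well as $\lambda=\pi^*\lambda$ and
\begin{equation}
\pi_*\psi_m=2g-3+m,\qquad \pi_*(\psi_m^2)=\kappa.  \label{pi2}
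\end{equation}

\subsection{Teichm\"uller Modular Forms and Slopes}

Let $g\geq 2$. A \emph{Teichm\"uller modular form} of weight $k$ is a section of $k\lambda$ on $\Mb_g$. We define
\begin{eqnarray}
s_g&=&\inf\{s: s\lambda-\delta\text{ is pseudo-effective}\},  \label{sg}\\
\sigma_g&=&\inf\{s: s\lambda-\delta_0\text{ is pseudo-effective}\}.  \label{sigmag}
\end{eqnarray}
Clearly $\sigma_g\leq s_g$. Since $\lambda$ is big, $s_g$ is also the infimum of $k/n$ over all $k$ and $n>0$ for which $k\lambda-n\delta$ has a nonzero section. The same holds for $\sigma_g$ with $\delta_0$ in place of $\delta$. For $g\geq 3$, $s_g$ is therefore the usual slope, namely the infimum of $a/\min_i b_i$ over effective divisors of class $a\lambda-\sum b_i\delta_i$ with all $b_i>0$.

We will need two known results. Pandharipande \cite{P} computed that on $\Mb_{g,1}$ the ratio of $\int\delta_0\psi_1^{3g-3}$ to $\int\lambda\psi_1^{3g-3}$ is $60/(g+4)$. Since $\psi_1$ is nef, this gives
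\begin{equation}
\sigma_g\geq\frac{60}{g+4}.  \label{Pand}
\end{equation}
Moriwaki \cite{Mo} proved that $(8g+4)\lambda-g\delta_0-\sum_{1\leq i\leq g/2}4i(g-i)\delta_i$ is weakly positive over $\mathcal{M}_g$, and in particular pseudo-effective. As $i(g-i)/(2g+1)\geq i/5$ for $i\leq g/2$, it follows that
\begin{equation}
\lambda-\sum_{1\leq i\leq g/2}\frac{i}{5}\,\delta_i\quad\text{is pseudo-effective.}  \label{Mori}
\end{equation}

\subsection{Weil--Petersson Volumes}

By \cite{M1}, the Weil--Petersson volume of the moduli space of hyperbolic surfaces with $m$ geodesic boundary components, each of length $L$, is
\begin{equation}
V_{g,m}(L)=\int_{\Mb_{g,m}}\exp\Big(2\pi^2\kappa+\frac{L^2}{2}\sum_{i=1}^m\psi_i\Big).  \label{Vgm}
\end{equation}
We write $V_{g,m}=V_{g,m}(0)$. The following inequalities are contained in Lemma 3.2 of \cite{M2}.

\begin{proposition}[Mirzakhani]
\label{Proposition_Mirz} For $m\geq 2$ and $L\geq 0$ we have
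\begin{eqnarray}
V_{g,m}\leq V_{g,m}(L)&\leq& e^{mL/2}\,V_{g,m},  \label{M_a}\\
V_{g-1,m+2}&\leq& V_{g,m}\qquad (g\geq 1).\quad\square  \label{M_b}
\end{eqnarray}
\end{proposition}

\section{Modular Forms of Small Slope}

\subsection{A Sewing Recursion}

For integers $k\geq 1$, $r\geq 0$ and a vector $\mathbf{e}=(e_1,\ldots,e_m)$ of non-negative integers we put
\begin{equation}
S_{g,m}(k,\mathbf{e},r)=H^0\Big(\Mb_{g,m},\;k\kappa+\sum_{i=1}^m e_i\psi_i-r\delta_0\Big).  \label{Sdef}
\end{equation}
Increasing $r$ gives a subspace. In the language of VOAs, $\mathbf{e}$ records the weights of the states inserted at the marked points, and $r$ is a lower bound for the weight of a state passing through any handle.

\begin{lemma}
\label{Lemma_exact} For $g\geq 1$ there is an exact sequence
\[
0\to S_{g,m}(k,\mathbf{e},r+1)\to S_{g,m}(k,\mathbf{e},r)\to S_{g-1,m+2}(k,(\mathbf{e},r,r),r).
\]
\end{lemma}

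\noindent\textbf{Proof.} Pull back a section by $\xi$. By (\ref{xi}) the result is a section of
\[
k\kappa+\sum_{i=1}^m e_i\psi_i+r(\psi_{m+1}+\psi_{m+2})-r\delta_0-r\Sigma.
\]
Multiplying by the canonical section of $r\Sigma$ embeds the space of such sections in $S_{g-1,m+2}(k,(\mathbf{e},r,r),r)$. Since $\Delta_0$ is reduced and is the image of $\xi$, the pullback is zero exactly when the section vanishes on $\Delta_0$. $\square$

\medskip
Let $T$ be a positive integer. By a \emph{$T$-cusp form} on $\Mb_{g,m}$ we mean a nonzero element of some space $S_{g,m}(k,\mathbf{e},r)$ with
\begin{equation}
r\geq Tk\quad\text{and}\quad e_i\leq r\ \text{ for all } i.  \label{Tcusp}
\end{equation}

\begin{corollary}
\label{Corollary_descent} If $g\geq 1$ and there is a $T$-cusp form on $\Mb_{g,m}$, then there is one on $\Mb_{g-1,m+2}$.
\end{corollary}

\noindent\textbf{Proof.} Increase $r$ until the given form does not lie in $S_{g,m}(k,\mathbf{e},r+1)$. This preserves (\ref{Tcusp}). The image of the form under the last map of Lemma \ref{Lemma_exact} is then nonzero, and the new exponents again satisfy (\ref{Tcusp}). $\square$

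\subsection{Existence of $T$-Cusp Forms}

For a positive integer $T$ we define
\begin{equation}
L=2\pi\sqrt{T},\qquad J=\lceil 2L^2e^L\rceil.  \label{LJ}
\end{equation}
The essential feature of the next result is that $J$ does not depend on $g$.

\begin{theorem}
\label{Theorem_exist} For every $g\geq 2$ there is a $T$-cusp form on $\Mb_{g,2J+2}$.
\end{theorem}

\noindent\textbf{Proof.} Let $G=g+J$ and consider the chain of spaces
\[
\mathcal{X}_j=\Mb_{G-j,2j+2},\qquad d_j=\dim\mathcal{X}_j=3G-1-j\qquad (0\leq j\leq G).
\]
Since $\mathcal{X}_J=\Mb_{g,2J+2}$, it suffices by Corollary \ref{Corollary_descent} to find a $T$-cusp form on $\mathcal{X}_j$ for some $j\leq J$. Suppose that there is none.

For $k\geq 1$ and $0\leq r\leq Tk$ define
\[
N_j(r)=\max\{\dim S_{G-j,2j+2}(k,\mathbf{e},r): 0\leq e_i\leq Tk\text{ for all }i\},
\]
and put $N_{G+1}(r)=0$. Our assumption implies that
\begin{equation}
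N_j(Tk)=0\qquad (j\leq J).  \label{assume}
\end{equation}
For $r<Tk$ we claim that
\begin{equation}
N_j(r+1)\geq N_j(r)-N_{j+1}(r).  \label{recursion}
\end{equation}
For $j<G$, apply Lemma \ref{Lemma_exact} to a vector $\mathbf{e}$ at which the maximum $N_j(r)$ is attained, and note that $(\mathbf{e},r,r)$ is one of the vectors allowed in $N_{j+1}(r)$. For $j=G$ the genus is zero and $N_G(r)$ does not depend on $r$.

For $x>1$ form the generating function
\[
R(r)=\sum_{j=0}^G x^jN_j(r).
\]
Multiplying (\ref{recursion}) by $x^j$ and summing over $j$ gives $R(r+1)\geq(1-x^{-1})R(r)$. Hence $R(Tk)\geq(1-x^{-1})^{Tk}R(0)$. Now $R(0)\geq N_0(0)$ and $N_j(Tk)\leq N_j(0)$, so that (\ref{assume}) yields
\begin{equation}
(1-x^{-1})^{Tk}N_0(0)\leq\sum_{J<j\leq G}x^jN_j(0).  \label{finitek}
\end{equation}

We now let $k\to\infty$ through sufficiently divisible integers, keeping $G$ and $T$ fixed. By Lemma \ref{Lemma_RR} of Appendix A we have $N_j(0)=(W_j+o(1))k^{d_j}$, where
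\[
W_j=\frac{1}{d_j!}\int_{\mathcal{X}_j}\Big(\kappa+T\sum_i\psi_i\Big)^{d_j}
=(2\pi^2)^{-d_j}\,V_{G-j,2j+2}(L).
\]
The second equality is (\ref{Vgm}), because $L^2/2=2\pi^2T$. Take $x=\varepsilon k$ for a fixed $\varepsilon>0$ and divide (\ref{finitek}) by $k^{d_0}$. Since $d_j+j=d_0$, we find in the limit that
\begin{equation}
e^{-T/\varepsilon}\,W_0\leq\sum_{J<j\leq G}\varepsilon^jW_j.  \label{limitk}
\end{equation}

Proposition \ref{Proposition_Mirz} gives
\[
V_{G-j,2j+2}(L)\leq e^{(j+1)L}V_{G-j,2j+2}\leq e^{(j+1)L}V_{G,2}\leq e^{(j+1)L}V_{G,2}(L),
\]
so that $W_j\leq e^L(2\pi^2e^L)^jW_0$. Choose $\varepsilon=(2\pi^2e^{L+1})^{-1}$. The right side of (\ref{limitk}) is then at most
\[
e^LW_0\sum_{j>J}e^{-j}<e^{L-J}W_0.
\]
Since $W_0>0$, we conclude that
\[
J<L+\frac{T}{\varepsilon}=L+\frac{e}{2}L^2e^L.
\]
As $L\geq 2\pi$, the right side is less than $2L^2e^L$. This contradicts (\ref{LJ}). $\square$

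\subsection{Removing the Marked Points}

When the number of marked points is small compared with the genus, they can be removed at little cost.

\begin{lemma}
\label{Lemma_forget} If $g\geq 2$ and there is a $T$-cusp form on $\Mb_{g,m}$, then
\[
\sigma_g\leq\frac{12}{1+T}+\frac{12m}{2g-2+m}.
\]
\end{lemma}

\noindent\textbf{Proof.} For real $u>0$ and $0\leq p\leq m$ let
\[
D_p(u)=u\kappa+r\sum_{i=1}^p\psi_i-r\delta_0,
\]
a class on $\Mb_{g,p}$. Since $e_i\leq r$ and $\psi_i$ is nef, the existence of the form shows that $D_m(k)$ is pseudo-effective. For $p\geq 1$, equations (\ref{pi1}) and (\ref{pi2}) give
\[
\pi_*(\psi_p\cdot D_p(u))=(2g-3+p)D_{p-1}(u)+(u+r)\kappa=(2g-3+p)D_{p-1}(u'),
\]
where
\[
u'+r=(u+r)\,\frac{2g-2+p}{2g-3+p}.
\]
By Lemma \ref{Lemma_push}, $D_{p-1}(u')$ is pseudo-effective whenever $D_p(u)$ is. After $m$ steps we obtain a pseudo-effective class $k'\kappa-r\delta_0$ on $\Mb_g$, with
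\[
k'+r=(k+r)\,\frac{2g-2+m}{2g-2}.
\]
By (\ref{kappa}) this class equals $12k'\lambda-(k'+r)\delta_0-k'(\delta-\delta_0)$. Therefore
\[
\frac{\sigma_g}{12}\leq\frac{k'}{k'+r}
=1-\Big(1-\frac{k}{k+r}\Big)\Big(1-\frac{m}{2g-2+m}\Big)
\leq\frac{1}{1+T}+\frac{m}{2g-2+m},
\]
using $r\geq Tk$. $\square$

\medskip
Combining this with Theorem \ref{Theorem_exist} we obtain

\begin{theorem}
\label{Theorem_upper} For all integers $g\geq 2$ and $T\geq 1$, with $J$ as in (\ref{LJ}),
\begin{equation}
\sigma_g\leq\frac{12}{1+T}+\frac{12(J+1)}{g+J}.  \label{upper}
\end{equation}
Consequently $\sigma_g\leq(48\pi^2+o(1))/\log^2g$ as $g\to\infty$.
\end{theorem}

\noindent\textbf{Proof.} Inequality (\ref{upper}) is Lemma \ref{Lemma_forget} with $m=2J+2$. For large $g$ take
\[
T=\Big\lfloor\frac{(\log g-5\log\log g)^2}{4\pi^2}\Big\rfloor.
\]
Then $e^L\leq g/\log^5g$ and $J=O(g/\log^3g)$. So the second term of (\ref{upper}) is $O(1/\log^3g)$, and the first is $(48\pi^2+o(1))/\log^2g$. $\square$

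\section{A Valence Inequality in Genus $g$}

\subsection{Deformation Along an Annulus}

An annulus of \emph{modulus} $y$ is a Riemann surface isomorphic to
\[
A_y=\{w\in\mathbb{C}/\mathbb{Z}: 0<\im w<y\}.
\]
For $y>0$ we define
\begin{equation}
Q(y)=\frac{1}{y^2}+2\sum_{p\geq 1}\frac{(2\pi p)^2}{\sinh^2(2\pi py)}.  \label{Qdef}
\end{equation}
Following the normalization of \cite{MTZ}, let
\[
E_2(\tau)=-\frac{1}{12}+2\sum_{p\geq 1}\frac{pq^p}{1-q^p},\qquad q=e^{2\pi i\tau},
\]
so that
\begin{equation}
E_2(-1/\tau)=\tau^2E_2(\tau)-\frac{\tau}{2\pi i}.  \label{E2}
\end{equation}

\begin{lemma}
\label{Lemma_Q} For $y>0$ we have
\[
\frac{1}{4\pi}\int_y^\infty Q(t)\,dt\leq\frac{1}{12}+\frac{1}{48y^2}.
\]
\end{lemma}

\noindent\textbf{Proof.} Integrating term by term, the left side is
\[
\frac{1}{4\pi y}+2\sum_{p\geq 1}\frac{p}{e^{4\pi py}-1}=\frac{1}{12}+\frac{1}{4\pi y}+E_2(2iy).
\]
By (\ref{E2}) this equals $\frac{1}{12}-\frac{1}{4y^2}E_2\big(\frac{i}{2y}\big)$. Finally $E_2\geq-\frac{1}{12}$ on the imaginary axis. $\square$

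\medskip
Let $X$ be a marked compact Riemann surface of genus $g$ containing an annulus $A\cong A_y$. For $\tau\in\mathbb{H}$ let $X_\tau$ be the deformation of $X$ by the Beltrami differential which vanishes off $A$ and equals
\begin{equation}
\mu_\tau\,\frac{d\bar w}{dw},\qquad \mu_\tau=\frac{iy-\tau}{iy+\tau},  \label{Beltrami}
\end{equation}
on $A$. Then $\tau\mapsto X_\tau$ is a holomorphic map into Teichm\"uller space, with $X_{iy}=X$. Since (\ref{Beltrami}) is the Beltrami differential of the affine map $s+it\mapsto s+\tau t/y$, the image of $A$ in $X_\tau$ is an annulus of modulus $\im\tau$. Let $\Omega(\tau)$ be the period matrix of $X_\tau$.

\begin{proposition}
\label{Proposition_curv} At $\tau=iy$ we have
\[
\partial_\tau\partial_{\bar\tau}\log\det\im\Omega(\tau)\geq-\frac{1}{4}Q(y).
\]
\end{proposition}

\noindent\textbf{Proof.} Put $Y=\im\Omega$. Since $\Omega$ is holomorphic and symmetric,
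\begin{equation}
\partial_\tau\partial_{\bar\tau}\log\det Y
=-\frac14\mathrm{Tr}\big(Y^{-1}\Omega'Y^{-1}\overline{\Omega'}\big)
=-\frac14\big\|Y^{-1/2}\Omega'Y^{-1/2}\big\|^2,  \label{HS}
\end{equation}
where $\|\cdot\|$ is the Hilbert--Schmidt norm. Let $\omega_1,\ldots,\omega_g$ be the normalized holomorphic differentials on $X$, and write $\omega_a=\phi_a\,dw$ on $A$, with $w=s+it$. The derivative of $\mu_\tau$ at $\tau=iy$ is $i/(2y)$. The Ahlfors--Rauch variational formula \cite{A} therefore gives
\[
\Omega'_{ab}=-2i\int_A\frac{i}{2y}\,\phi_a\phi_b\,ds\,dt=B(\phi_a,\phi_b),
\qquad B(\phi,\tilde\phi)=\frac1y\int_A\phi\tilde\phi\,ds\,dt.
\]
Here $B$ is a bilinear form on the Hilbert space $\mathcal{H}$ of square integrable holomorphic functions on $A$.

By the Riemann bilinear relations, $\frac i2\int_X\omega_a\wedge\bar\omega_b=Y_{ab}$. Hence $Y^{-1/2}\Omega'Y^{-1/2}$ is the matrix, in an orthonormal basis, of the pullback of $B$ under the restriction map from holomorphic differentials on $X$ to $\mathcal{H}$. This map has operator norm at most $1$. So the norm in (\ref{HS}) is at most $\|B\|$.

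The functions $f_p=e^{2\pi ipw}/c_p$, for $p\in\mathbb{Z}$, form an orthonormal basis of $\mathcal{H}$, where $c_p^2=\int_0^ye^{-4\pi pt}\,dt$. We have $B(f_p,f_{p'})=0$ unless $p'=-p$, and
\[
B(f_0,f_0)=\frac1y,\qquad
B(f_p,f_{-p})=\frac{1}{c_pc_{-p}}=\frac{2\pi p}{\sinh(2\pi py)}\quad(p\neq 0).
\]
Thus $\|B\|^2=Q(y)$. $\square$

\subsection{The Maximum Principle}

An annulus in $X$ is \emph{essential} if its core curve is not contractible in $X$. For $X$ of genus $g\geq 2$ let $y(X)$ be the supremum of the moduli of its essential annuli. The supremum is attained, by a normal family argument. The function $y(X)$ is continuous on $\mathcal{M}_g$, because a $K$-quasiconformal map changes moduli by a factor of at most $K$.

Let $\mathrm{sys}(X)$ be the length of a shortest closed geodesic in the hyperbolic metric of $X$. The core of $A_y$ has length $\pi/y$ in the complete hyperbolic metric of $A_y$. The Schwarz--Pick lemma therefore gives
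\begin{equation}
y(X)\leq\pi/\mathrm{sys}(X).  \label{Pick}
\end{equation}

\begin{theorem}
\label{Theorem_valence} Let $g\geq 2$, and suppose that $y(X)\geq y_0>0$ for all $X\in\mathcal{M}_g$. Then
\begin{equation}
s_g\geq\frac{48y_0^2}{1+4y_0^2}.  \label{valence}
\end{equation}
\end{theorem}

\noindent\textbf{Proof.} Let $F$ be a nonzero section of $k\lambda-n\delta$ with $n>0$, so that $k>0$ by (\ref{Pand}). By Lemma \ref{Lemma_Q} it is enough to show that $4\pi n/k\leq\int_{y_0}^\infty Q$. Suppose that this fails. Choose $y_*\in(0,y_0)$ and $\eta>0$ with
\[
\beta=(1+\eta)\int_{y_*}^\infty Q(t)\,dt<\frac{4\pi n}{k}.
\]
Define $H$ on $[y_*,\infty)$ by $H(y_*)=H'(y_*)=0$ and $H''=(1+\eta)Q$. Then $H$ is increasing and $H(y)\leq\beta y$.

On Teichm\"uller space write $F=f\,(\omega_1\wedge\cdots\wedge\omega_g)^k$ with $f$ holomorphic. The function
\[
u=\frac1k\log|f|^2+\log\det\im\Omega
\]
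is $1/k$ times the logarithm of the squared Hodge norm of $F$, and so it descends to $\mathcal{M}_g$. Consider the continuous function
\[
\Phi:\mathcal{M}_g\to[-\infty,\infty),\qquad\Phi(X)=u(X)+H(y(X)).
\]

We first show that $\Phi$ tends to $-\infty$ at the boundary. Let $X$ tend to a stable curve whose nodes have sewing parameters $\rho_1,\ldots,\rho_l$, and put $\Lambda=\max_a\log(1/|\rho_a|)$, so that $\Lambda\to\infty$. The product $\rho_1\cdots\rho_l$ is a local equation for the boundary. We use two standard estimates. The Hodge norm of a local generator of $\lambda$ is bounded by a power of $\Lambda$ \cite{F}, and $\mathrm{sys}(X)\sim 2\pi^2/\Lambda$ \cite{W}. Together with (\ref{Pick}) they give
\[
u(X)\leq-\frac{2n}{k}\Lambda+O(\log\Lambda),\qquad
H(y(X))\leq\Big(\frac{\beta}{2\pi}+o(1)\Big)\Lambda.
\]
Since $\beta/2\pi<2n/k$, the claim follows.

Thus $\Phi$ attains a finite maximum at some $X\in\mathcal{M}_g$. Let $A\subset X$ be an essential annulus of modulus $y=y(X)$, and note that $y>y_*$. Form the family $X_\tau$ of (\ref{Beltrami}). Then $y(X_\tau)\geq\im\tau$, so that for $\tau$ near $iy$
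\[
u(X_\tau)+H(\im\tau)\leq\Phi(X_\tau)\leq\Phi(X),
\]
with equality throughout at $\tau=iy$. The function on the left therefore has a local maximum at $iy$. But $f(X)\neq 0$, so $\log|f(X_\tau)|^2$ is harmonic near $iy$. By Proposition \ref{Proposition_curv}, at $\tau=iy$,
\[
\partial_\tau\partial_{\bar\tau}\big(u(X_\tau)+H(\im\tau)\big)
\geq-\frac14Q(y)+\frac14H''(y)=\frac\eta4Q(y)>0.
\]
This is impossible at a local maximum. $\square$

\subsection{Wide Annuli}

It remains to find a wide annulus on every surface. We include the standard argument. For $\ell>0$ put
\[
m(\ell)=\frac{2}{\ell}\arctan\sinh\frac{\ell}{4}.
\]
This function is decreasing, since $\arctan\sinh$ is concave on $[0,\infty)$ and vanishes at $0$. Also $m(\ell)\sim\pi/\ell$ as $\ell\to\infty$.

\begin{lemma}
\label{Lemma_collar} For $X$ of genus $g\geq 2$ we have
\[
y(X)\geq m(\mathrm{sys}(X))\geq m(2\log(4g-2)).
\]
\end{lemma}

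\noindent\textbf{Proof.} Let $\gamma$ be a shortest closed geodesic, of length $\ell$. It is simple. Suppose that two distinct lifts of $\gamma$ to the hyperbolic plane lie at distance less than $\ell/2$. Project a shortest arc between them to $X$, and close it up by an arc of $\gamma$ of length at most $\ell/2$. This gives a noncontractible loop of length less than $\ell$, which is impossible. So the points at distance less than $\ell/4$ from $\gamma$ form an embedded annulus. Its metric is $dr^2+\ell^2\cosh^2r\,ds^2$ with $s\in\mathbb{R}/\mathbb{Z}$, so its modulus is
\[
\int_{-\ell/4}^{\ell/4}\frac{dr}{\ell\cosh r}=m(\ell).
\]
An open disc of radius $\ell/2$ embeds in $X$. Comparing areas gives $2\pi(\cosh(\ell/2)-1)\leq 4\pi(g-1)$, and hence $\ell\leq 2\log(4g-2)$. $\square$

\begin{corollary}
\label{Corollary_lower} Inequality (\ref{valence}) holds for all $g\geq 2$ with $y_0=m(2\log(4g-2))$. In particular $s_g\geq(12\pi^2-o(1))/\log^2g$ as $g\to\infty$. $\square$
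\end{corollary}

\section{Separating Degenerations}

We now have an upper bound for $\sigma_g$ and a lower bound for $s_g$. In this section we show that the two slopes are asymptotically equal. As in \cite{FP}, the method is to restrict a form to $\Delta_i$.

Let $F$ be a nonzero Teichm\"uller modular form of weight $a$ and genus $g$. Let $b_i\geq 0$ be its exact order of vanishing along $\Delta_i$. We assume that $b_0>0$ and put $\theta=a/b_0$. The infimum of $\theta$ over all such $F$ is $\sigma_g$.

\begin{lemma}
\label{Lemma_bi} We have $b_1/b_0\geq 12-\theta$, and for $2\leq i\leq g/2$
\begin{equation}
\frac{b_i}{b_0}\geq\frac{i-1}{6}(\sigma_i-\theta).  \label{bi}
\end{equation}
\end{lemma}

\noindent\textbf{Proof.} Regard $F$ as a section of $a\lambda-\sum b_j\delta_j$. As such it does not vanish identically on $\Delta_i$. Map $\Mb_{i,1}$ to $\Mb_g$ by attaching a fixed smooth pointed curve of genus $g-i$. For a general choice of this curve the pullback of $F$ is nonzero. The classes $\lambda$, $\delta_0$ and $\delta_i$ pull back to $\lambda$, $\delta_0$ and $-\psi_1$, and the other $\delta_j$ pull back to effective classes. Hence
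\[
a\lambda+b_i\psi_1-b_0\delta_0
\]
is effective on $\Mb_{i,1}$. For $i=1$ we have $\lambda=\psi_1=\delta_0/12$, which gives the first assertion.

For $i\geq 2$, multiply by $\psi_1$ and push forward to $\Mb_i$. By (\ref{pi2}) and Lemma \ref{Lemma_push}, the class $(2i-2)(a\lambda-b_0\delta_0)+b_i(12\lambda-\delta)$ is pseudo-effective. Adding $b_i\delta$, we find that $(2i-2)a+12b_i\geq(2i-2)\sigma_ib_0$. This is (\ref{bi}). $\square$

\begin{lemma}
\label{Lemma_K} Let $K>0$, and suppose that $b_i\geq b_0$ for all $i\leq\min(K/\theta,g/2)$. Then $s_g\leq(1+5/K)\theta$. The hypothesis always holds for $K=4$.
\end{lemma}

\noindent\textbf{Proof.} Add $5\theta/K$ times the class (\ref{Mori}) to the effective class $\theta\lambda-\sum(b_i/b_0)\delta_i$. In the sum, $\lambda$ has coefficient $(1+5/K)\theta$. The coefficient of $-\delta_i$ is $b_i/b_0+i\theta/K$, which is at least $1$ for every $i$. This proves the first assertion.

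Now let $1\leq i\leq\min(4/\theta,g/2)$. If $i=1$ then $b_1/b_0\geq 12-\theta\geq 8$. If $i\geq 2$ then (\ref{Pand}) and (\ref{bi}) give
\[
\frac{b_i}{b_0}\geq\frac{10(i-1)}{i+4}-\frac{(i-1)\theta}{6}\geq\frac53-\frac23=1.\quad\square
\]

\begin{proposition}
\label{Proposition_compare} For all $g\geq 2$ we have $\sigma_g\leq s_g\leq\frac94\sigma_g$. Furthermore $s_g/\sigma_g\to 1$ as $g\to\infty$.
\end{proposition}

\noindent\textbf{Proof.} The first assertion follows from Lemma \ref{Lemma_K} with $K=4$. Together with Corollary \ref{Corollary_lower} it shows that $(i-1)\sigma_i\to\infty$ as $i\to\infty$.

Fix $K>0$, and choose $i_0\geq 1$ such that $(i-1)\sigma_i\geq K+6$ for all $i>i_0$. By Theorem \ref{Theorem_upper}, $\sigma_g<4/i_0$ for all large $g$. For such $g$ consider any form $F$ with $\theta\leq 4/i_0$. Then $b_i\geq b_0$ for $i\leq i_0$, by the last assertion of Lemma \ref{Lemma_K}. For $i_0<i\leq\min(K/\theta,g/2)$, inequality (\ref{bi}) gives $b_i/b_0\geq(K+6-K)/6=1$. Hence $s_g\leq(1+5/K)\theta$. Taking the infimum over $F$ gives $s_g\leq(1+5/K)\sigma_g$ for all large $g$. Since $K$ is arbitrary, the result follows. $\square$

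\medskip
Theorem \ref{Theorem_upper}, Corollary \ref{Corollary_lower} and Proposition \ref{Proposition_compare} together give the main result.

\begin{theorem}
\label{Theorem_main} As $g\to\infty$,
\[
\frac{12\pi^2-o(1)}{\log^2g}\leq\sigma_g\leq s_g\leq\frac{48\pi^2+o(1)}{\log^2g}.
\]
In particular, the slope of $\Mb_g$ tends to zero. $\square$
\end{theorem}

\begin{remark}
(i) The bounds are effective. For $T=2$ we have $J<1.2\times 10^6$, so (\ref{upper}) gives $\sigma_g<6$ for all $g\geq 10^7$. For $T=4$ we have $J<10^8$, so that $s_g\leq\frac94\sigma_g<6$ for all $g\geq 10^{10}$. We have not tried to optimize these thresholds.

(ii) We do not determine whether $s_g\log^2g$ has a limit. Theorem \ref{Theorem_main}, Theorem \ref{Theorem_valence} and Lemma \ref{Lemma_collar} imply that the largest systole in genus $g$ is at least $(1-o(1))\log g$, while the area bound is $(2+o(1))\log g$. The factor $4$ between our two constants is the square of this gap.
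\end{remark}

\section{Partition Functions and the Schottky Problem}

Let $V$ be a holomorphic VOA of central charge $c$, that is, a strongly rational VOA which is its own only irreducible module. By \cite{Co}, \cite{CC}, it has a genus $g$ partition function
\[
Z_{V,g}\in H^0\big(\Mb_g,\tfrac c2\lambda\big).
\]
The sewing parameter $\rho$ of a handle is a local equation for $\Delta_0$ at a general point. The definition of $\sigma_g$ and Theorem \ref{Theorem_main} give the following higher genus form of the statement that the terms of order at most $c/24$ determine the character of $V$.

\begin{corollary}
\label{Corollary_Z} Let $\varepsilon>0$. For all sufficiently large $g$ the following holds for every $c$. If $V$ and $W$ are holomorphic VOAs of central charge $c$, and the expansions of $Z_{V,g}$ and $Z_{W,g}$ in $\rho$ agree in all orders
\[
n\leq(1+\varepsilon)\,\frac{c\log^2g}{24\pi^2},
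\]
then $Z_{V,g}=Z_{W,g}$. $\square$
\end{corollary}

In the other direction, modular invariance alone cannot do much better.

\begin{corollary}
\label{Corollary_cusp} Let $0<\varepsilon<1$. For all sufficiently large $g$, and all sufficiently divisible $c$ (depending on $g$), there is a nonzero Teichm\"uller modular form of genus $g$ and weight $c/2$ which vanishes along every boundary divisor to order at least
\[
(1-\varepsilon)\,\frac{c\log^2g}{96\pi^2}.\quad\square
\]
\end{corollary}

Adding such a form to a partition function preserves modular invariance. It also leaves unchanged, in every degeneration, all contributions from states below the stated weight. So for no constant $C$ do modular invariance and the terms of order at most $Cc$ determine a form of weight $c/2$ in every genus.

\begin{remark}
The forms of Corollary \ref{Corollary_cusp} are obtained by counting, and we do not claim that they arise from VOAs. For the Moonshine module, the approach of \cite{Co}, \cite{CC} requires the vanishing of a form of weight $12$ with a double zero along $\Delta_0$. This would follow from $\sigma_g>6$, which we have shown to be false for large $g$. Whether such forms exist in the particular weight $12$ is not decided here.
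\end{remark}

Finally, a Siegel modular form of degree $g$ and weight $k$ whose Fourier--Jacobi expansion begins in order $n$ pulls back, under the period map, to a section of $k\lambda-n\delta_0$. This is the link between slopes and the Schottky problem described in \cite{CFM}. We obtain

\begin{corollary}
Let $\varepsilon>0$. For all sufficiently large $g$, every Siegel modular form of degree $g$ with $k/n\leq(12\pi^2-\varepsilon)/\log^2g$ vanishes on the locus of Jacobians. $\square$
\end{corollary}

\section{Appendix A: Positivity and Riemann--Roch}

The coarse space of $\Mb_{g,m}$ is a normal, $\mathbb{Q}$-factorial projective variety. Positivity of a class on the stack means positivity of the corresponding rational class on the coarse space.

\begin{lemma}
\label{Lemma_push} Let $D$ be a pseudo-effective class and $N$ a nef class on $\Mb_{g,m}$. Then $\pi_*(N\cdot D)$ is pseudo-effective on $\Mb_{g,m-1}$.
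\end{lemma}

\noindent\textbf{Proof.} By continuity we may take $D$ to be an effective rational divisor and $N$ to be ample and rational. A general member of a very ample multiple of $N$ meets $D$ in an effective cycle of codimension two. Its direct image is an effective divisor, possibly zero. $\square$

\begin{lemma}
\label{Lemma_RR} Fix $g$, $m\geq 2$ and a positive integer $T$. Put $d=3g-3+m$ and $P=\kappa+T\sum_i\psi_i$. There is a positive integer $\nu$ such that, as $k\to\infty$ through multiples of $\nu$,
\[
\max_{0\leq e_i\leq Tk}\dim S_{g,m}(k,\mathbf{e},0)=\frac{k^d}{d!}\int_{\Mb_{g,m}}P^d+O(k^{d-1}).
\]
\end{lemma}

\noindent\textbf{Proof.} Choose $\nu$ so that $\nu P$ descends to the coarse space and each $\nu\psi_i$ has a nonzero section. This is possible because $\psi_i$ is big. Multiplication by powers of these sections embeds $S_{g,m}(k,\mathbf{e},0)$ in
\begin{equation}
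H^0\Big(\Mb_{g,m},\;kP-\sum_if_i\psi_i\Big),  \label{twist}
\end{equation}
where $0\leq f_i<\nu$ and $f_i\equiv-e_i\pmod\nu$. There are finitely many possible vectors $(f_i)$, independently of $k$. Since $m\geq 2$, a general pointed curve has no nontrivial automorphisms. Hence the direct image of $-\sum f_i\psi_i$ on the coarse space is a coherent sheaf of generic rank one. As $P$ is ample, Serre vanishing and the asymptotic Riemann--Roch theorem show that each space (\ref{twist}) has dimension $\frac{k^d}{d!}\int P^d+O(k^{d-1})$. This gives the upper bound. The choice $e_i=Tk$ for all $i$ gives the lower bound. $\square$

\end{document}
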